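# Online Learning Guided Solvers for Nonreversible Markov Chains with Polylogarithmic Query Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many matrix-vector products are needed to solve $x=b+Nx$ when $N$ is an unknown nonnegative $n\times n$ matrix with $\|(I-N)^{-1}\|_\infty\le H$. The problem includes policy evaluation, PageRank and directed Laplacian systems. Value iteration uses about $H$ products, and no Krylov-type method does substantially better on nonreversible chains. We show that $\mathrm{polylog}(nH/\varepsilon)$ products with $N$ and $N^\top$ suffice for accuracy $\varepsilon$. To our knowledge, such a bound was previously available only for symmetric systems, and all bounds for the general case were polynomial in $\min\{n,H\}$. The same result holds for optimal stopping, and it yields stationary distributions and Perron roots without polynomial dependence on a spectral gap. Our method is a quasi-Newton proximal extragradient iteration whose Jacobian approximation is produced by online learning. Its main new component is a set of polylogarithmically many secant equations that controls the nonsymmetric part of the approximation error.

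## 1 Introduction

This paper concerns the inclusion
$$0\in (I-N)x-b+g(x), \tag{1}$$
where $N\in\mathbb R^{n\times n}$ is entrywise nonnegative with spectral radius below one, and $g$ is a known monotone term acting on each coordinate separately. The matrix is available only through *queries*, each returning $Ny$ or $N^\top y$ for a chosen vector $y$.

For $g=0$, problem (1) is a general nonsingular M-matrix system. If $N=\gamma P$ for a transition matrix $P$, it is policy evaluation, and its transpose is PageRank. If $g$ is a normal cone, it is an optimal stopping problem. The natural measure of difficulty is the *horizon* $H\ge\|(I-N)^{-1}\|_\infty$, which equals $1/(1-\gamma)$ in the discounted case. We first review what is known about the number of queries.

**Iterative methods and their lower bounds.** Value iteration solves the linear problem with $O(H\log(H/\varepsilon))$ queries. Momentum improves $H$ to $\sqrt H$ for reversible chains [GG23], and acceleration is also possible under assumptions on the complex spectrum [AGQS22]. Anderson acceleration [GS18] and splitting with a given approximate model [RWGF22] have been studied as well.

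For general chains, methods whose iterates stay in the span of earlier residuals cannot substantially improve on value iteration [GG23, LR23]. Transposed products do not remove this obstruction, because on a directed path each product extends the support of a vector by one step. Without sign constraints, polynomial lower bounds hold for all algorithms [Nem92, BHSW20]. These results leave open whether a polynomial dependence on the horizon is necessary for Markov chains.

**Solvers that read the matrix.** Directed Laplacian systems can be solved in nearly linear time [CKP+16, CKP+17, CKK+18], and so can M-matrix systems [AJSS19]. These algorithms sample and eliminate individual entries. In our model, obtaining the entries takes $n$ queries.

**Learning the matrix from products.** Jiang and Mokhtari [JM24] showed that the rate of a proximal extragradient method is governed by the error of its Jacobian approximation. They controlled this error by online learning over a convex set that encodes the structure of the Jacobian. Their advantage over the extragradient method is guaranteed after a number of iterations polynomial in the dimension; see [MP26] for recent refinements.

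For matrix games, learning the payoff matrix reduces the number of products from $\tilde O(\varepsilon^{-1})$ to $\tilde O(\varepsilon^{-2/3})$ [KOS26], which is optimal for deterministic algorithms [KS26]. For packing and covering programs, deterministic algorithms need $\Omega(\varepsilon^{-1})$ products despite nonnegativity [DK26].

The closest work to ours is [JLM+23]. It combines matrix multiplicative weights, random projections and a homotopy to learn spectral approximations of *symmetric* Laplacians and M-matrices from polylogarithmically many products. That argument uses the fact that each edge contributes a positive semidefinite matrix, which fails for directed edges.

**Contributions.** We show that nonreversibility is not a barrier. With probability at least $1-p$, our algorithm solves (1) to $\ell_\infty$-error $\varepsilon\|b\|_\infty$ using
$$O\big(\Lambda^8+\Lambda^5\log(1/\varepsilon)\big)\ \text{ queries},\qquad \Lambda=\log(nH/p). \tag{2}$$
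It assumes no sparsity, reversibility or condition on the spectrum, and it needs no knowledge of the stationary distribution.

We take from [JM24] the principle that the convergence analysis should define an online problem for the Jacobian. Two changes are needed to remove the polynomial dependence on $n$. First, a learner that moves the Jacobian by gradient steps pays a squared Frobenius distance, which can be of order $n$. Our learner instead chooses the directions in which the Jacobian is tested, and its regret depends only on $\log n$. Second, each choice of the learner is a full-rank matrix that must be answered with few queries. We prove that this is possible using secant equations along partitions of unity at logarithmically many scales.

### 1.1 Overview

The algorithm has three levels.

- At the top, a diagonal scaling reduces (1) to a strongly monotone problem (Section 6), which we solve by a quasi-Newton proximal extragradient iteration (Section 3).
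- In the middle, an online learning procedure builds the Jacobian approximation for that iteration (Section 4).
- At the bottom, a $\mathsf{Secant}$ oracle answers each round of the online problem (Section 5).

## 2 Preliminaries

### 2.1 Assumptions

**Assumption 2.1.** The matrix $N$ is entrywise nonnegative and has spectral radius below one. We have $n\ge2$, and we know a number $H\ge 2$ with $\|(I-N)^{-1}\|_\infty\le H$.

**Assumption 2.2.** We have $g(x)=g_1(x_1)\times\dots\times g_n(x_n)$, where each $g_u$ is a known maximal monotone operator on $\mathbb R$ with $0\in g_u(0)$.

We work in exact arithmetic and count only queries. The entries of $N$ are arbitrary reals, so they cannot be decoded from the digits of one product. We write $\operatorname{sym}X=(X+X^\top)/2$, use $|\cdot|$ for the Euclidean norm, and set $|x|_Q^2=x^\top Qx$.

### 2.2 Jacobian structures

Call $M\in\mathbb R^{n\times n}$ *balanced* if its off-diagonal entries are nonpositive, $M\mathbf 1\ge0$ and $M^\top\mathbf 1\ge0$. The balanced matrices form a closed convex cone $\mathcal M$.

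We associate with $M\in\mathcal M$ a directed graph on $\mathcal V=\{0,1,\dots,n\}$. It has no loops, and its weights are
$$w_{uv}=-M_{uv},\qquad w_{u0}=(M\mathbf 1)_u,\qquad w_{0v}=(M^\top\mathbf 1)_v\qquad(u,v\ge1,\ u\ne v).$$
A vector or matrix $X$ with $n$ rows is regarded as a function $u\mapsto X_u$ on $\mathcal V$ with $X_0=0$. A real array $(\delta_{uv})$ is a *circulation* if $\sum_v\delta_{uv}=\sum_v\delta_{vu}$ for every $u$. In that case $\sum_{u,v}\delta_{uv}(f(v)-f(u))=0$ for every function $f$.

**Lemma 2.1.** *For $M\in\mathcal M$, the weights form a nonnegative circulation of total weight at most $2\operatorname{tr}M$. Moreover,*
$$(MX)_u=\sum_v w_{uv}(X_u-X_v),\qquad \operatorname{tr}(X^\top MX)=\tfrac12\sum_{u,v}w_{uv}|X_u-X_v|^2, \tag{3}$$
*and $\operatorname{sym}M\succeq\frac12\min_u\big((M\mathbf 1)_u+(M^\top\mathbf 1)_u\big)I\succeq0$.*

*Proof.* The in-degree and out-degree of $u\ge1$ both equal $M_{uu}$. Those of vertex $0$ both equal $\mathbf 1^\top M\mathbf 1\le\operatorname{tr}M$. The first identity in (3) follows from the definition of $w$. For the second, sum
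$$2\langle X_u,X_u-X_v\rangle=|X_u-X_v|^2+|X_u|^2-|X_v|^2$$
against the circulation $w$. The last claim follows by keeping only the edges incident to $0$. ∎

### 2.3 Approximation measures

For $R\succ0$, let $\|X\|_{[R]}=\|R^{-1/2}XR^{-1/2}\|_{\rm op}$. If $R\preceq cR'$, then $\|X\|_{[R']}\le c\|X\|_{[R]}$.

In Sections 3–5, $M$ is an unknown balanced matrix, accessible through products with $M$ and $M^\top$. It satisfies
$$\|M\|_{\rm op}\le1,\qquad U:=\operatorname{sym}M\succeq I/\kappa \tag{4}$$
for a known $\kappa\ge1$. We set $U_\tau=U+\tau I$ and
$$m=\lfloor\log_2(n+1)\rfloor+1,\qquad J=\lceil\log_2(100\sqrt{n\kappa})\rceil,\qquad L=4\cdot10^5\,m^4J .$$

**Definition 2.1.** A matrix $B\in\mathcal M$ is a *$\tau$-model* of $M$ if
$$\|\operatorname{sym}(B-M)\|_{[U_\tau]}\le\tfrac14\qquad\text{and}\qquad\|B-M\|_{[U_\tau]}\le L .$$

Measuring a nonsymmetric error against the symmetric part follows [CKP+17]. The second condition does not follow from the first. On a long directed cycle, the skew part exceeds the symmetric part by a factor proportional to the length.

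## 3 Quasi-Newton proximal extragradient iteration

Consider the inclusion $0\in Mx-b+g(x)$. A strongly monotone linear map plus a maximal monotone operator has exactly one zero [BC17], so there is a unique solution $x^*$. Given a $\tau$-model $B$, let $Q=\operatorname{sym}B+\tau I$ and $\eta=1/(3L)$. Starting from $x_0=0$, we repeat
$$\begin{aligned}
&\text{find }\hat x_k\text{ with}\quad 0\in Q(\hat x_k-x_k)+\eta\big(Mx_k-b+B(\hat x_k-x_k)+g(\hat x_k)\big),\\
&x_{k+1}=\hat x_k-\eta Q^{-1}(M-B)(\hat x_k-x_k).
\end{aligned} \tag{5}$$
The first line has a unique solution because $\operatorname{sym}B\succeq0$. An iteration uses two queries.

This is a hybrid proximal extragradient step [SS99, Tse00] with an approximate Jacobian, as in [JM24]. Here the approximation also supplies the metric $Q$.

**Proposition 3.1.** *If $B$ is a $\tau$-model with $0<\tau\le1/\kappa$, then $\frac34U\preceq Q\preceq\frac52U$ and*
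$$|x_{k+1}-x^*|_Q^2\le\Big(1-\frac1{8L}\Big)|x_k-x^*|_Q^2 .$$

*Proof.* We have $\frac34U_\tau\preceq Q\preceq\frac54U_\tau$ and $U\preceq U_\tau\preceq2U$. This gives the first claim and $\|M-B\|_{[Q]}\le4L/3$. Hence $|x_{k+1}-\hat x_k|_Q\le\frac12|\hat x_k-x_k|_Q$.

By (5), $Q(x_{k+1}-x_k)=-\eta v_k$ for some $v_k\in M\hat x_k-b+g(\hat x_k)$. Monotonicity of $g$ gives
$$\langle v_k,\hat x_k-x^*\rangle\ge|\hat x_k-x^*|_U^2\ge\tfrac25|\hat x_k-x^*|_Q^2 .$$
Expanding the squares, we obtain
$$\begin{aligned}
|x_{k+1}-x^*|_Q^2-|x_k-x^*|_Q^2&=-2\eta\langle v_k,\hat x_k-x^*\rangle+|x_{k+1}-\hat x_k|_Q^2-|x_k-\hat x_k|_Q^2\\
&\le-\tfrac{4\eta}5|\hat x_k-x^*|_Q^2-\tfrac34|x_k-\hat x_k|_Q^2\\
&\le-\tfrac{2\eta}5|x_k-x^*|_Q^2 .
\end{aligned}$$
Finally, $2\eta/5\ge1/(8L)$. ∎

## 4 Jacobian approximation update via online learning

### 4.1 From convergence rate to online learning

Proposition 3.1 identifies the two errors that the Jacobian update must control. Both are measured in a norm that depends on the unknown $M$. As in [JLM+23], we handle this by halving $\tau$ in stages. By (4), the zero matrix is a $4$-model, so it suffices to turn a $2\tau$-model into a $\tau$-model.

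Fix $\tau\in(\frac1{2\kappa},2]$ and a $2\tau$-model $B^\circ$. For the rest of this section and in Section 5, let $Q=\operatorname{sym}B^\circ+\tau I$. The feasible set of the stage is
$$\mathcal Z=\big\{B\in\mathcal M:\ \operatorname{sym}B\preceq2Q,\ \ \|B-B^\circ\|_{[Q]}\le4L\big\}.$$
This set is convex, compact and known to the algorithm. With $E=Q^{-1/2}(B-M)Q^{-1/2}$, we collect the two errors in the symmetric $4n\times4n$ matrix
$$\Phi(B)=\operatorname{diag}\left(\tfrac12\operatorname{sym}E,\ -\tfrac12\operatorname{sym}E,\ \frac1{8L}\begin{bmatrix}0&E\\E^\top&0\end{bmatrix}\right).$$
The map $\Phi$ is affine. A product with $\Phi(B)$, or with a sum of such matrices, costs $O(1)$ queries.

**Lemma 4.1.** *We have $\frac12U_\tau\preceq Q\preceq\frac32U_\tau$ and $M\in\mathcal Z$. Every $B\in\mathcal Z$ satisfies $\|\Phi(B)\|_{\rm op}\le1$. If in addition $\lambda_{\max}(\Phi(B))\le\frac1{12}$, then $B$ is a $\tau$-model.*

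*Proof.* Since $U_{2\tau}\preceq2U_\tau$, we have $\|\operatorname{sym}(B^\circ-M)\|_{[U_\tau]}\le\frac12$ and $\|B^\circ-M\|_{[U_\tau]}\le2L$. The first inequality gives the bounds on $Q$. Then $U\preceq2Q$ and $\|B^\circ-M\|_{[Q]}\le4L$, so $M\in\mathcal Z$.

For $B\in\mathcal Z$, both $\operatorname{sym}B$ and $U$ lie between $0$ and $2Q$. Hence $\|\operatorname{sym}E\|_{\rm op}\le2$, and the triangle inequality gives $\|E\|_{\rm op}\le8L$. Moreover,
$$\lambda_{\max}(\Phi(B))=\|\Phi(B)\|_{\rm op}=\max\big\{\tfrac12\|\operatorname{sym}E\|_{\rm op},\ \tfrac1{8L}\|E\|_{\rm op}\big\}.$$
If this is at most $\frac1{12}$, then $\|\operatorname{sym}E\|_{\rm op}\le\frac16$ and $\|E\|_{\rm op}\le\frac{2L}3$. Passing from $Q$ to $U_\tau$ multiplies these bounds by at most $\frac32$. ∎

The quantity $\lambda_{\max}(\Phi(B))$ is the maximum of $\langle Y,\Phi(B)\rangle$ over positive semidefinite $Y$ of unit trace. This suggests an online problem. In round $t$, a learner chooses $Y_t$. We answer with a matrix $B_t\in\mathcal Z$, and the learner gains $\langle Y_t,\Phi(B_t)\rangle$. If the gains and the regret are both small, then the average of the $B_t$ is a $\tau$-model.

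### 4.2 Online learning with a secant oracle

The following oracle supplies the answers.

**Definition 4.1.** The oracle $\mathsf{Secant}(F;q)$ receives a routine for multiplying by a nonsingular symmetric matrix $F\in\mathbb R^{4n\times4n}$. With probability at least $1-q$, it returns $B\in\mathcal Z$ such that $\langle F^2,\Phi(B)\rangle\le\frac1{32}\operatorname{tr}F^2$.

For the learner we use matrix multiplicative weights [AK07]. Its regret bound is as follows. Let $\Phi_1,\dots,\Phi_T$ be symmetric matrices of order $D$ and norm at most one, and let $\xi\in(0,1]$. If $Y_t$ is $\exp(\xi\sum_{i<t}\Phi_i)$ divided by its trace, then
$$\lambda_{\max}\Big(\sum_{t}\Phi_t\Big)\le\sum_t\langle Y_t,\Phi_t\rangle+\xi T+\frac{\ln D}\xi. \tag{6}$$

**Subroutine 1 (one stage).** Let $T=\lceil48^2\ln(4n)\rceil$. Fix a polynomial $\mathsf p$ with $|\mathsf p(s)e^{-s/2}-1|\le\frac1{400}$ for $|s|\le T/48$. A Taylor polynomial of degree $O(\log n)$ suffices.

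1. For $t=1,\dots,T$, set $S_t=\frac1{48}\sum_{i<t}\Phi(B_i)$ and $F_t=\mathsf p(S_t)$, and call $B_t=\mathsf{Secant}(F_t;q)$.
2. Return $\bar B=\frac1T\sum_tB_t$.

The matrix $F_t$ is never formed. A product with it costs $O(\log n)$ queries.

**Lemma 4.2.** *If every oracle call succeeds, then $\bar B$ is a $\tau$-model.*

*Proof.* Let $Y_t=e^{S_t}/\operatorname{tr}e^{S_t}$. The matrices $Y_t$ and $F_t^2/\operatorname{tr}F_t^2$ have common eigenvectors. Corresponding eigenvalues differ by a factor of at most $(401/399)^2\le1+\frac1{96}$. So the two matrices are within $\frac1{96}$ in nuclear norm, and
$$\langle Y_t,\Phi(B_t)\rangle\le\tfrac1{32}+\tfrac1{96}=\tfrac1{24}.$$
By (6) with $\xi=\frac1{48}$, we get $\lambda_{\max}(\Phi(\bar B))\le\frac1{24}+\frac1{48}+\frac1{48}=\frac1{12}$. Since $\bar B\in\mathcal Z$, Lemma 4.1 applies. ∎

## 5 Implementation of the secant oracle

The true matrix $M$ belongs to $\mathcal Z$ and has $\Phi(M)=0$. We will find a few vectors $y$ such that *every* $B\in\mathcal Z$ satisfying the secant equations $By=My$ is a valid answer.

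By (3), the first two blocks of $\Phi$ give nonnegative combinations of squared edge lengths, and a random projection preserves these. The third block gives a sum of terms $\langle f(u),h(v)-h(u)\rangle$, which are only of first order in the edge length. Sections 5.1 and 5.2 show that suitable secant equations cancel the first-order part.

### 5.1 Test functions

Let $\rho$ be a metric on $\mathcal V$ and let $s>0$. We use the standard ball-carving decomposition [LS93]. Partitions of unity of this kind also appear in Lipschitz extension [LN05].

**Lemma 5.1.** *The set $\mathcal V$ can be partitioned into clusters, each with a center and one of $m$ colors, with two properties. Each cluster lies within distance $4s(m-1)$ of its center, and distinct clusters of the same color are more than $4s$ apart.*

*Proof.* To build one color, mark all uncolored points as available. Take the first available point $c$, and let $D_j$ be the set of available points within distance $4sj$ of $c$. Choose the least $j\ge0$ for which $D_{j+1}$ has at most twice as many points as $D_j$. Then $2^j\le n+1$, so $j\le m-1$.

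Make $D_j$ a cluster with center $c$, mark $D_{j+1}$ as unavailable, and repeat until no point is available. The resulting clusters are more than $4s$ apart and contain at least half of the uncolored points. Hence $m$ colors suffice. ∎

Let $C_i$ be the set of points of color $i$. We define
$$\phi_i(u)=\max\{0,\,1-\rho(u,C_i)/s\},\qquad\psi_i=\phi_i\Big/\sum_{i'}\phi_{i'},$$
with $\phi_i=0$ if $C_i$ is empty. We call $\psi_1,\dots,\psi_m$ the *test functions at scale $s$*. Each $\phi_i$ is $(1/s)$-Lipschitz and $\sum_i\phi_i\ge1$, so
$$\sum_i|\psi_i(v)-\psi_i(u)|\le2m\,\rho(u,v)/s. \tag{7}$$

At most one cluster of color $i$ is within distance $2s$ of a point $u$. Let $c_i(u)$ be its center if there is one, and let $c_i(u)=u$ otherwise. In both cases $\rho(u,c_i(u))\le4ms$. For a vector-valued function $f$ on $\mathcal V$, define the smoothed function
$$f_s(u)=\sum_i\psi_i(u)\,f(c_i(u)).$$
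It is used only in the analysis. For a circulation $\delta$, write
$$\mathcal Df(u)=\sum_v\delta_{uv}\big(f(v)-f(u)\big),\qquad\mathcal E=\sum_{u,v}|\delta_{uv}|\,\rho(u,v)^2 .$$

**Lemma 5.2.** *Let $f$ be a $1$-Lipschitz map from $(\mathcal V,\rho)$ to a Euclidean space. Then:*

*(a) $|f_s(u)-f(u)|\le4ms$ for all $u$, and $f_s$ is $17m^2$-Lipschitz.*

*(b) If $\mathcal D\psi_i=0$ for all $i$, then $\sum_u|\mathcal Df_s(u)|\le9m\,\mathcal E/s$. If in addition $s$ is at least the diameter of $\rho$, then $\mathcal Df_s=0$.*

*Proof.* The first bound holds because $f_s(u)$ is an average of values of $f$ within distance $4ms$ of $u$. Since $\sum_i\psi_i=1$,
$$f_s(v)-f_s(u)=\sum_i\big(\psi_i(v)-\psi_i(u)\big)\big(f(c_i(u))-f(u)\big)+e(u,v), \tag{8}$$
where
$$e(u,v)=\sum_i\psi_i(v)\big(f(c_i(v))-f(c_i(u))\big).$$
By (7), the sum in (8) has norm at most $8m^2\rho(u,v)$.

Suppose $\rho(u,v)\le s$. If $\psi_i(v)>0$, then $v$ is within $s$ of a cluster of color $i$, and $u$ is within $2s$ of the same cluster. Thus $c_i(u)=c_i(v)$, and so $e(u,v)=0$. If instead $\rho(u,v)>s$, then
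$$|e(u,v)|\le\rho(u,v)+8ms\le9m\,\rho(u,v)\le9m\,\rho(u,v)^2/s .$$
This proves (a).

For (b), multiply (8) by $\delta_{uv}$ and sum over $v$. The vectors $f(c_i(u))-f(u)$ do not depend on $v$. The sum in (8) therefore contributes
$$\sum_i\mathcal D\psi_i(u)\big(f(c_i(u))-f(u)\big)=0 .$$
Hence $\mathcal Df_s(u)=\sum_v\delta_{uv}e(u,v)$, and both claims follow from the bounds on $e$. ∎

### 5.2 Circulations that satisfy the secant equations

The next lemma is the key step. Its proof telescopes over scales and always applies $\mathcal D$ to the smoother factor, in the manner of a paraproduct decomposition [Bon81].

**Lemma 5.3.** *Suppose all distances between distinct points lie in $[\theta,\,2^J\theta/5]$, and let $s_j=2^j\theta/5$ for $0\le j\le J$. Let $\delta$ be a circulation with $\mathcal D\psi=0$ for every test function $\psi$ at each of these scales. Then all $1$-Lipschitz maps $f,h$ into a common Euclidean space satisfy*
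$$\Big|\sum_u\langle f(u),\mathcal Dh(u)\rangle\Big|\le740\,m^4J\,\mathcal E .$$

*Proof.* Write $\Omega(f,h)=\sum_u\langle f(u),\mathcal Dh(u)\rangle$. Summing the increments of $\langle f,h\rangle$ against the circulation $\delta$ gives, for arbitrary $f$ and $h$,
$$\Omega(f,h)+\Omega(h,f)=-\sum_{u,v}\delta_{uv}\langle f(v)-f(u),\,h(v)-h(u)\rangle. \tag{9}$$

Let $f^j=f_{s_j}$ and $h^j=h_{s_j}$. Since $4s_0<\theta$, all clusters at scale $s_0$ are singletons of one color. Hence $f^0=f$ and $h^0=h$. Since $s_J$ is at least the diameter, Lemma 5.2(b) gives $\mathcal Dh^J=0$. Therefore
$$\Omega(f,h)=\sum_{j=0}^{J-1}\Big(\Omega(f^j-f^{j+1},\,h^j)+\Omega(f^{j+1},\,h^j-h^{j+1})\Big).$$

By Lemma 5.2(a), the differences $f^j-f^{j+1}$ and $h^j-h^{j+1}$ are bounded by $12ms_j$ and are $34m^2$-Lipschitz. Lemma 5.2(b) then gives
$$|\Omega(f^j-f^{j+1},h^j)|\le12ms_j\cdot\frac{9m\mathcal E}{s_j}=108m^2\mathcal E .$$
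For the second term, we exchange the arguments using (9):
$$\begin{aligned}
|\Omega(f^{j+1},h^j-h^{j+1})|&\le|\Omega(h^j-h^{j+1},f^{j+1})|+17m^2\cdot34m^2\,\mathcal E\\
&\le(54m^2+578m^4)\,\mathcal E .
\end{aligned}$$
Each scale thus contributes at most $740m^4\mathcal E$. ∎

### 5.3 The oracle

**Subroutine 2 ($\mathsf{Secant}(F;q)$).** Split the rows of $F$ into four blocks $F^{(1)},\dots,F^{(4)}$ with $n$ rows each.

1. Draw $G\in\mathbb R^{4n\times d}$ with independent $\mathcal N(0,1/d)$ entries, where $d=O(\log(n/q))$. Compute $X^{(i)}=Q^{-1/2}F^{(i)}G$ for $i=1,\dots,4$.
2. Define
$$\rho_0(u,v)=2\Big(\sum_{i=3,4}|X^{(i)}_u-X^{(i)}_v|^2\Big)^{1/2},\qquad\theta=\sqrt{\frac{\tau}{200n}}\,\max_{u,v}\rho_0(u,v).$$
Let $\rho(u,v)=\max\{\rho_0(u,v),\theta\}$ for $u\ne v$.
3. Let $\mathcal T$ consist of the columns of $X^{(1)}$ and $X^{(2)}$, together with the vectors $(\psi(u)-\psi(0))_{u\ge1}$ for all test functions $\psi$ of $\rho$ at the scales $s_0,\dots,s_J$.
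4. Query $My$ for each $y\in\mathcal T$. Among the $B\in\mathcal Z$ with $By=My$ for all $y\in\mathcal T$, return the one closest to $B^\circ$ in Frobenius norm.

Step 4 is a least-change update with several secant equations. It is feasible because $M\in\mathcal Z$. If an earlier random failure leaves any step undefined, the algorithm stops.

**Lemma 5.4.** *Subroutine 2 satisfies Definition 4.1. It uses $d$ products with $F$ and at most $2d+m(J+1)$ further queries.*

*Proof.* The query count is immediate. Multiplying $F$ by a positive constant changes neither the output nor the claim, so assume $\operatorname{tr}F^2=1$. Let $Z^{(i)}=Q^{-1/2}F^{(i)}$ and $\beta=1/200$. Then
$$\sum_{i=1}^4\operatorname{tr}\big(Z^{(i)\top}QZ^{(i)}\big)=1. \tag{10}$$

By the Johnson–Lindenstrauss lemma [DG03], with probability at least $1-q$,
$$(1-\beta)|Z^{(i)}_u-Z^{(i)}_v|^2\le|X^{(i)}_u-X^{(i)}_v|^2\le(1+\beta)|Z^{(i)}_u-Z^{(i)}_v|^2 \tag{11}$$
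for all $i$ and all $u,v\in\mathcal V$. We argue on this event. It concerns all pairs of vertices, so the dependence of $B$ on $G$ causes no difficulty.

Let $w$ and $\hat w$ be the weights of $M$ and $B$. Set
$$a_i=\operatorname{tr}(Z^{(i)\top}MZ^{(i)}),\qquad\hat a_i=\operatorname{tr}(Z^{(i)\top}BZ^{(i)}).$$
These numbers are nonnegative. Since $M,B\in\mathcal Z$, equation (10) gives $\sum_i(a_i+\hat a_i)\le4$. By the definition of $\Phi$,
$$\langle F^2,\Phi(B)\rangle=\frac{\hat a_1-a_1}2-\frac{\hat a_2-a_2}2+\frac1{4L}\operatorname{tr}\big(Z^{(3)\top}(B-M)Z^{(4)}\big). \tag{12}$$

*The symmetric terms.* For $i=1,2$ we have $BX^{(i)}=MX^{(i)}$. By (3) and (11),
$$(1-\beta)\hat a_i\le(1+\beta)a_i,\qquad(1-\beta)a_i\le(1+\beta)\hat a_i .$$
Hence $|\hat a_i-a_i|\le\beta(a_i+\hat a_i)$, and the first two terms of (12) total at most $2\beta=\frac1{100}$.

*The nonsymmetric term.* We check the hypotheses of Lemma 5.3 for the circulation $\delta=\hat w-w$.

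Because $F$ is nonsingular, (11) implies $\theta>0$, so $\rho$ is a metric. Its diameter is $\theta\sqrt{200n/\tau}\le20\theta\sqrt{n\kappa}\le2^J\theta/5$. By (11), the maps $u\mapsto Z^{(3)}_u$ and $u\mapsto Z^{(4)}_u$ are $1$-Lipschitz.

For each test function $\psi$, the secant equation and (3) give $\mathcal D\psi(u)=0$ for $u\ge1$. The same holds at $u=0$, because $\sum_u\mathcal D\psi(u)=0$ for a circulation.

It remains to bound $\mathcal E$. By (11) and (3),
$$\sum_{u,v}(w_{uv}+\hat w_{uv})\rho_0(u,v)^2\le5\cdot2\sum_{i=3,4}(a_i+\hat a_i)\le40 .$$
Since $Q\succeq\tau I$, equations (10) and (11) give $\max\rho_0^2\le10/\tau$, and so $\theta^2\le1/(20n)$. Next, $U\preceq I$ and $\operatorname{sym}B\preceq2Q\preceq3U_\tau\preceq9I$. By Lemma 2.1, the total weight of $w+\hat w$ is therefore at most $20n$. Using $\rho^2\le\rho_0^2+\theta^2$ and $|\delta|\le w+\hat w$, we conclude that $\mathcal E\le41$.

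By (3), the trace in (12) equals $-\sum_u\langle Z^{(3)}_u,\mathcal DZ^{(4)}(u)\rangle$. Lemma 5.3 bounds the last term of (12) by
$$\frac{41\cdot740\,m^4J}{4L}\le\frac1{50}.$$
The claim follows from $\frac1{100}+\frac1{50}\le\frac1{32}$. ∎

## 6 Complexity analysis

### 6.1 Main result

**Theorem 6.1.** *Suppose Assumption 2.1 holds. Let $p\in(0,\frac12)$ and $\Lambda=\log(nH/p)$. There is a randomized preprocessing phase with $O(\Lambda^8)$ queries after which, with probability at least $1-p$, the following holds.*

*For every $b$, every $g$ satisfying Assumption 2.2 and every $\varepsilon\in(0,\frac12)$, problem (1) has a unique solution $x^*$. A point $x$ with $\|x-x^*\|_\infty\le\varepsilon\|b\|_\infty$ is found using $O(\Lambda^5\log(nH/\varepsilon))$ further queries.*

The reduction to balanced matrices follows [CKP+16, AJSS19]. We give its proof to confirm that it uses only matrix-vector products.

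*Proof.* For $0\le\lambda\le2nH$, let $A_\lambda=(1+\lambda)I-N$. The Neumann series shows that, entrywise,
$$\frac{I}{1+\lambda}\le A_\lambda^{-1}\le A_0^{-1},\qquad N\le A_0^{-1}.$$
Hence $\|A_\lambda^{-1}\|_\infty\le H$ and $\|A_\lambda^{-\top}\|_\infty\le nH$. Also, both $\|A_\lambda\|_\infty$ and $\|A_\lambda^\top\|_\infty$ are at most $4nH$.

Call $(\ell,r)$ a *scaling for $\lambda$* if every entry of $A_\lambda r$ and of $A_\lambda^\top\ell$ lies in $[\frac12,\frac32]$. We proceed in three steps.

**Step 1: A scaling gives a solver.** The bounds above show that a scaling satisfies
$$\frac1{2(1+\lambda)}\le r_u\le\frac32H,\qquad\frac1{2(1+\lambda)}\le\ell_u\le\frac32nH .$$
Define
$$M=\frac{\operatorname{diag}(\ell)\,A_\lambda\operatorname{diag}(r)}{9n^2H^3}.$$
This matrix is balanced, and $\|M\|_{\rm op}\le1$. Before the division, its row sums are at least $\ell_u/2$ and its column sums are at least $r_u/2$. By Lemma 2.1, condition (4) therefore holds with $\kappa=108n^3H^4$. In particular, $L=O(\Lambda^5)$. A product with $M$ or $M^\top$ costs one query.

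Starting from the $4$-model $0$, run Subroutine 1 for $\tau=2,1,\frac12,\dots$, stopping after the first stage with $\tau\le1/\kappa$. There are $O(\Lambda^2)$ oracle calls. We take $q=p/(c\Lambda^3)$ for a large constant $c$, so each call costs $O(\Lambda^2)$ queries by Lemma 5.4. If all calls succeed, Lemma 4.2 yields a $\tau$-model $B$ with $\tau\le1/\kappa$, at a cost of $O(\Lambda^4)$ queries.

Now consider $0\in A_\lambda x-b+g(x)$. Substitute $x=\operatorname{diag}(r)\tilde x$ and multiply by $\operatorname{diag}(\ell)/(9n^2H^3)$. The result is
$$0\in M\tilde x-\tilde b+\tilde g(\tilde x),$$
where $\tilde g$ satisfies Assumption 2.2 because $g$ acts coordinatewise. This inclusion has a unique solution $\tilde x^*$. Taking the inner product with $\tilde x^*$ gives $|\tilde x^*|\le\kappa|\tilde b|$.

All norms involved are equivalent up to factors polynomial in $nH$. By Proposition 3.1, iteration (5) therefore reaches error $\varepsilon\|b\|_\infty$ in $O(L\log(nH/\varepsilon))$ queries. Since $B^\top$ is a $\tau$-model of $M^\top$, the same bound holds for systems with $A_\lambda^\top$.

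**Step 2: A solver gives the next scaling.** Let $\lambda'=\lambda/2$ if $\lambda>1/(2nH)$, and let $\lambda'=0$ otherwise. Set $W=(\lambda-\lambda')A_\lambda^{-1}$. We claim that
$$\|W^j\|_\infty\le nH\,2^{-j},\qquad\|(W^\top)^j\|_\infty\le nH\,2^{-j}\qquad(j\ge0). \tag{13}$$
If $\lambda'=0$, this follows from $\lambda nH\le\frac12$. Otherwise, let $z=A_0^{-1}\mathbf 1$, whose entries lie in $[1,H]$. Then $A_\lambda z\ge\lambda z$, so $Wz\le z/2$. Since $W\ge0$, the first bound follows. The second follows in the same way from $A_0^{-\top}\mathbf 1$, whose entries lie in $[1,nH]$.

The vector $y^*=A_{\lambda'}^{-1}\mathbf 1$ is the fixed point of
$$y\mapsto A_\lambda^{-1}\big(\mathbf 1+(\lambda-\lambda')y\big).$$
Iterate this map from $y_0=0$, computing each step to $\ell_\infty$-error $\zeta$. By (13),
$$\|y_j-y^*\|_\infty\le(nH)^22^{-j}+2nH\zeta .$$
For $j=O(\log(nH))$ and $\zeta=1/(32n^2H^2)$, the right side is at most $1/(8nH)$. Then $\|A_{\lambda'}y_j-\mathbf 1\|_\infty\le\frac12$. The transposed iteration supplies the left vector, so we obtain a scaling for $\lambda'$.

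All right-hand sides have norm polynomial in $nH$. By Step 1, each of these $O(\Lambda)$ solves costs $O(\Lambda^6)$ queries.

**Step 3: Counting queries.** For $\lambda=2nH$, the vectors $\ell=r=\mathbf 1/(1+\lambda)$ form a scaling. Alternating Steps 1 and 2, we reach $\lambda=0$ after $O(\Lambda)$ levels, each costing $O(\Lambda^7)$ queries. There are $O(\Lambda^3)$ oracle calls in total, so all succeed with probability at least $1-p$. Step 1 at $\lambda=0$ then gives the stated solver. It is deterministic, so its guarantee holds simultaneously for all $b$, $g$ and $\varepsilon$. ∎

### 6.2 Special cases: policy evaluation, stationary distributions, and Perron roots

**Corollary 6.2.** *Let $P$ be an $n\times n$ stochastic matrix and let $\varepsilon,p\in(0,\frac12)$. Each task below can be solved with probability at least $1-p$. The number of queries is polylogarithmic in $n$, $1/\varepsilon$, $1/p$ and the stated parameter.*

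*(a) Parameter $1/(1-\gamma)$. Given $f,h\in[-1,1]^n$, approximate to $\ell_\infty$-error $\varepsilon$ the solution of $V=f+\gamma PV$, or of $V=\max\{h,\,f+\gamma PV\}$.*

*(b) Parameter $t$. Given $t$ such that every row of $P^t$ is within $\ell_1$-distance $\frac12$ of the stationary distribution $\pi$, approximate $\pi$ to $\ell_1$-error $\varepsilon$.*

*(c) Parameter $K$. Suppose a nonzero matrix $N\ge0$ has a positive eigenvector whose entries differ by a factor of at most a known $K$. Approximate its spectral radius $\varrho$ to relative error $2\varepsilon$.*

*Proof.* (a) Take $N=\gamma P$. The first equation is (1) with $g=0$. For the second, let $x=V-h$ and $b=f+\gamma Ph-h$, and let each $g_u$ be the normal cone of $[0,\infty)$. Then (1) reads $\min\{x,(I-N)x-b\}=0$, which is the required equation. In both cases $\|b\|_\infty\le3$.

(b) Take $1-\gamma=\varepsilon/(8t)$, $N=\gamma P^\top$, $b=(1-\gamma)e_1$ and $H=n/(1-\gamma)$. The matrix $(P^\top)^t$ halves the $\ell_1$-norm of vectors with zero sum. Hence
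$$\|x^*-\pi\|_1\le(1-\gamma)\sum_{j\ge0}\|(P^\top)^je_1-\pi\|_1\le4t(1-\gamma)=\varepsilon/2 .$$
It suffices to compute $x^*$ to $\ell_\infty$-error $\varepsilon/(2n)$.

(c) The eigenvector gives $\|N^j\|_\infty\le K\varrho^j$. Thus $\varrho\in[\|N\|_\infty/K,\ \|N\|_\infty]$, and one query reveals $\|N\|_\infty$.

For a trial value $\sigma$, run the solver on $N/\sigma$ with $b=\mathbf 1$, $H=2K/\varepsilon$ and accuracy $1/(2+2H)$. Accept if it returns $x>0$ with $Nx<\sigma x$. Acceptance certifies $\varrho<\sigma$. If $\sigma\ge(1+\varepsilon)\varrho$, then Assumption 2.1 holds and a successful run accepts. The query bound applies to every run, whether or not the assumption holds.

Bisection with $O(\log(K/\varepsilon))$ trials and a union bound therefore ends with an upper endpoint in $[\varrho,(1+2\varepsilon)\varrho]$. ∎

## 7 Conclusion

We showed that M-matrix systems, and their versions with a known coordinatewise monotone term, can be solved with polylogarithmically many matrix-vector products. The polynomial lower bounds for accelerated value iteration on a fixed chain therefore do not extend to general algorithms with two-sided access. The proof turns the rate of a proximal extragradient iteration into an online problem, and answers each round with secant equations at all scales of a metric chosen by the learner.

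The result concerns queries. Between queries, the algorithm solves semidefinite programs and monotone inclusions of size polynomial in $n$, and we make no claim of a faster running time. We have not optimized the powers of the logarithms. The method uses randomness and products with $N^\top$, and we do not know whether either is necessary for policy evaluation. The query complexity of Markov decision processes with several unknown actions per state also remains open.
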